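\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{problem}{Problem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Inat}{I^{\natural}}
\newcommand{\Cnat}{C^{\natural}}
\newcommand{\CI}{\mathit{CI}}
\newcommand{\CKI}{\mathit{CKI}}
\newcommand{\KHI}{\mathit{KHI}}

\title{A knot Floer complex from singular instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

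\begin{abstract}
We show that the reduced singular instanton complex of a knot, with local coefficients, becomes after completion an Alexander-graded complex over a power series ring in two variables $U$ and $V$. It is an instanton counterpart of the full knot Floer complex, and setting $U=V=0$ recovers sutured instanton knot homology with its grading. We calculate the complex, and the uncompleted homology module, for every knot with an instanton L-space surgery. This includes all torus knots and all algebraic knots. The grading comes from a connection on instanton homology, defined by a Seifert surface.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Let $Z_3$ be the orbifold obtained from $S^1\times S^2$ by putting a cone angle $\pi$ along three parallel circles. Kronheimer and Mrowka \cite{KMrel} computed the singular instanton homology, with local coefficients, of this orbifold and of its counterparts with more strands. Their motivation came from knots in $S^3$. If a knot $K$ is tied into one strand of $Z_3$, the instanton complex of the result splits into two halves. One half is a complex $\Cnat(K)$ over the ring
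\[
  \cR=\C[\tau_1^{\pm1},\tau_2^{\pm1},\tau_3^{\pm1}],
\]
which has a variable for each strand. Its homology, which we write as $\Inat(K)$, is the complexification of the module $\Inat(K;\Gamma_3)$ of \cite[\S7.5]{KMrel}. It is a version in characteristic zero of the invariant used to study concordance in \cite{KMconc}, and the calculations of \cite{KMrel} were offered as a first step towards finding it for torus knots.

Daemi and Scaduto placed invariants of this kind in an equivariant framework \cite{DS1} and found the irreducible homology of torus knots \cite{DS2}. The associated concordance invariants of two-bridge knots were computed in \cite{DISST}. These results do not determine the module for a general torus knot. In Heegaard Floer theory the natural comparison is with the knot Floer complex \cite{OSknot,Ras}, a complex over a polynomial ring in $U$ and $V$ whose gradings make it very rigid. The introduction to \cite{DS1} records the expectation that equivariant singular instanton homology should have an Alexander grading too. The sutured instanton knot homology $\KHI(K)$ does have one \cite{KMsut}. Li and Ye \cite{LY} constructed analogues of the horizontal and vertical differentials on $\KHI(K)$ and determined that group for L-space knots, while pointing out that no analogue of the full differential was known. This paper is concerned with the following.

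\begin{problem}[$\star$]
Find a counterpart of the full knot Floer complex in instanton theory, and calculate the module $\Inat(K)$ for torus knots.
\end{problem}

\subsection{Statement of the results}

The variables $U$ and $V$ turn out to be explicit elements of $\cR$. Write $\theta_j=\tau_j\,\partial/\partial\tau_j$, and set
\[
 P=\tau_1\tau_2\tau_3+\frac{\tau_1}{\tau_2\tau_3}+\frac{\tau_2}{\tau_1\tau_3}+\frac{\tau_3}{\tau_1\tau_2},
 \qquad \delta_j=-\tfrac12\theta_jP .
\]
With the abbreviations $\tau=\tau_1$ and $\delta=\delta_1$, define
\begin{equation}\label{eq:UV}
\begin{aligned}
 U&=\delta-(\tau-\tau^{-1}), &\qquad V&=\delta+(\tau-\tau^{-1}),\\
 U'&=\delta-(\tau+\tau^{-1}), & V'&=\delta+(\tau+\tau^{-1}).
\end{aligned}
\end{equation}
Let $\Bbbk$ be an algebraic closure of $\C(\tau_3)$, and let
\[
  \cO=\Bbbk[[\tau_1-1,\tau_2-1]]=\Bbbk[[U,V]],\qquad \m=(U,V)\subset\cO .
\]
(The second description of $\cO$ follows from \eqref{eq:delta-restricted} below.)

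\begin{theorem}\label{thm:structure}
Let $K$ be an oriented knot in $S^3$. Then $\Cnat(K)\otimes_{\cR}\cO$ is homotopy equivalent to a $\Z/2$-graded complex $\CKI(K)$ of free $\cO$-modules of finite rank, having a basis whose elements carry integer weights, with the following properties.
\begin{enumerate}
\item[(a)] The differential vanishes modulo $\m$, and it preserves weights when $U$ and $V$ are given weights $-1$ and $+1$.
\item[(b)] The basis elements of weight $j$ span a space isomorphic to $\KHI(K,j)\otimes\Bbbk$, by an isomorphism respecting the mod $2$ gradings. In particular, the graded Euler characteristic is the Alexander polynomial $\Delta_K(t)$, and the largest weight is the genus of $K$.
\item[(c)] After inverting $U$ or $V$, the homology is free of rank one and lies in even degree.
\item[(d)] The graded isomorphism class of $\CKI(K)$ is an invariant of $K$.
\end{enumerate}
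\end{theorem}

In (b), the relative mod $2$ grading of $\KHI(K)$ is normalized so that its Euler characteristic is $1$.

A knot $K\subset S^3$ is a \emph{positive instanton L-space knot} if some positive surgery $Y$ on $K$ has $\dim I^{\sharp}(Y)=|H_1(Y)|$. Its Alexander polynomial then has the form
\[
  \Delta_K(t)=\sum_{i=0}^{2k}(-1)^it^{n_i},\qquad n_0>n_1>\dots>n_{2k}.
\]
(This is proved in \cite{LY}, and will reappear in section~\ref{sec:Lspace}.) Define a monomial ideal by
\[
\begin{gathered}
 J_K(U,V)=\bigl(U^{a_i}V^{b_i} : 0\le i\le k\bigr),\\
 a_i=\sum_{j=1}^{i}(n_{2j-2}-n_{2j-1}),\qquad b_i=\sum_{j=i+1}^{k}(n_{2j-1}-n_{2j}).
\end{gathered}
\]

\begin{theorem}\label{thm:Lspace}
Let $K$ be a positive instanton L-space knot. Then $\Inat(K)$ lies in even degree, and as an $\cR$-module it is isomorphic to the ideal
\[
   J_K(U,V)\cdot J_K(U',V')\subset\cR .
\]
The complex $\Cnat(K)$ is equivalent to a projective resolution of this ideal. The complex $\CKI(K)$ has a basis $x_0,\dots,x_{2k}$, in which $x_i$ has weight $n_i$, with $dx_{2i}=0$ and
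\[
   dx_{2i-1}=U^{\,n_{2i-2}-n_{2i-1}}x_{2i-2}-V^{\,n_{2i-1}-n_{2i}}x_{2i}.
\]
\end{theorem}

The theorem applies to positive torus knots, because they have lens space surgeries. For example,
\[
\begin{gathered}
 J_{T_{2,2k+1}}=(U,V)^k,\qquad J_{T_{3,4}}=(V^3,\,UV,\,U^3),\\
 J_{T_{4,5}}=(V^6,\,UV^3,\,U^3V,\,U^6).
\end{gathered}
\]
It also applies to all algebraic knots (section~\ref{subsec:examples}). In these cases $\CKI(K)$ is the staircase familiar from Heegaard Floer theory \cite{OSlens}. Mirror images give dual complexes and connected sums give tensor products, so $\Cnat(K)$ is also determined for every connected sum of these knots and their mirrors.

The source of the grading can be described briefly. A closed surface in a $3$-manifold defines an operator on instanton homology. A surface whose boundary lies on the singular set does not define an $\cR$-linear operator, but we shall see that it defines a \emph{connection}: an operator $\nabla$ with $\nabla(fy)=\xi(f)y+f\nabla y$, for an explicit vector field $\xi$. On $\cO$, this vector field is a unit times $V\partial_V-U\partial_U$, and the weights are eigenvalues of the normalized connection. The use of surfaces with boundary is suggested by Fukaya--Floer homology \cite{BD2}, and differentiating a Floer complex in its coefficients is a device known from symplectic topology; see \cite{Sei}, for example. The input from \cite{KMrel} is the set of relations for $Z_3$, which determine $\xi$.

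\subsection{Outline}

Section~\ref{sec:setup} fixes notation and collects the standard results that we use. In section~\ref{sec:connection} we construct the connection and the complex $\CKI(K)$. Section~\ref{sec:trefoil} treats the trefoil, and with it a knot in $S^1\times S^2$ which allows a comparison with $\KHI$. The two gradings are identified in section~\ref{sec:compare}, and Theorem~\ref{thm:Lspace} is proved in section~\ref{sec:Lspace}. Section~\ref{sec:further} contains a consequence for concordance and some further remarks.

\section{Instanton homology with three strands}\label{sec:setup}

\subsection{The complex and its operators}

We follow the conventions of \cite[\S2]{KMrel}, with complex coefficients. Let $S$ be the $2$-sphere with three orbifold points $p_1,p_2,p_3$, so that $Z_3=S^1\times S$, and let $L_j=S^1\times\{p_j\}$. By a \emph{knot} we mean an oriented knot $K$ in a closed, oriented $3$-manifold $Y$, together with a closed $1$-manifold $w\subset Y\setminus K$ representing $w_2$. Unless we say otherwise, $w$ is empty. Let $Z(K)$ be the connected sum of pairs formed from $(Y,K)$ and $Z_3$ along $L_1$. We continue to write $L_1,L_2,L_3$ for the components of its singular set, and $S$ for a fiber disjoint from the connected sum region. The unknot in $S^3$ is $K_0$, so $Z(K_0)=Z_3$.

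Let $\cB$ be the space of irreducible orbifold connections on $Z=Z(K)$, modulo the determinant-$1$ gauge group. Along $L_j$ the adjoint bundle splits as $\R\oplus\mathbb V_j$. Given a framing of $L_j$, the holonomy of the $2$-plane bundle $\mathbb V_j$ is a map $h_j:\cB\to\R/\Z$. Let $\tilde\cB$ be the $\Z^3$-cover on which each $h_j$ lifts to a real-valued function $\tilde h_j$. The instanton complex $\CI(Z)$ with coefficients in $\Gamma_3$ is the Floer complex of $\tilde\cB$, with $\tau_j$ acting as the deck transformation that adds $1$ to $\tilde h_j$. Its homology is $I(Z)$. It has a relative $\Z/4$ grading, of which we shall mostly retain only the parity.

By a \emph{complex} we mean a $\Z/2$-graded complex of finitely generated projective modules over $\cR$, over a localization of $\cR$, or over $\cO$. These rings have finite global dimension, so quasi-isomorphisms are homotopy equivalences and homotopy idempotents split. Over a local ring, every complex is equivalent to a \emph{minimal} one, whose differential vanishes modulo the maximal ideal. An equivalence between minimal complexes is an isomorphism. We also use the following fact.
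\begin{enumerate}
\item[($*$)] If the homology of a complex lies in one parity and has a projective resolution of length at most two, then the complex is equivalent to that resolution.
\end{enumerate}
To see this, lift the terms of the resolution one at a time. The last step uses the vanishing of the homology in the other parity.

The bundle with $w_2$ dual to $S$ on the cylinder defines an operator $\epsilon$ on $\CI(Z)$. It has degree $2$ and its square is homotopic to $1$. The complex $\Cnat(K)$ is the summand on which $\epsilon=1$. For a point $x$ of $\operatorname{Spec}\cR$ with residue field $\kappa(x)$, we write
\[
  r_x(K)=\dim_{\kappa(x)}H\bigl(\Cnat(K)\otimes\kappa(x)\bigr).
\]
This is the rank of the minimal model at $x$. Reversing the orientation of $Z$ dualizes the complex, so for a knot in $S^3$ with mirror image $\bar K$, the complex $\Cnat(\bar K)$ is dual to $\Cnat(K)$.

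Let $\mathbb E$ be the universal $\mathit{SO}(3)$ bundle. The slant product with $-\frac14p_1(\mathbb E)$ gives an operator $\mu(F)$ for each closed surface $F$, and an operator $\beta$ for the class of a point. Let $\hat\delta_j$ be the operator defined by the class $\frac12e(\mathbb V_j)$ at $p_j$.

\begin{lemma}\label{lem:relations}
On $\Cnat(K)$, the operator $\hat\delta_j$ is chain homotopic to multiplication by $\delta_j\in\cR$, and $\beta$ is chain homotopic to $\tau^2+\tau^{-2}-\delta^2$.
\end{lemma}

\begin{proof}
The complex $\CI(Z_3)$ has zero differential. It is freely generated by the relative invariant $\one$ of $D^2\times S$ together with $\epsilon\one$. The relations in it are given in \cite[\S7.4]{KMrel}; they come from the calculation in \cite[\S5.4]{KMrel} when the monopole number is recorded separately on each strand. They read
\[
  \mu(S)+\tfrac12(\nu_1\hat\delta_1+\nu_2\hat\delta_2+\nu_3\hat\delta_3)+\epsilon\,\tau_1^{\nu_1}\tau_2^{\nu_2}\tau_3^{\nu_3}=0,
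\]
for the four choices of signs with $\nu_1\nu_2\nu_3=1$. Multiplying by $\nu_j$ and adding, we obtain $\hat\delta_j=\epsilon\delta_j$. A neighborhood of $S$ in $\R\times Z(K)$ has boundary $Z_3$. Stretching along this boundary, as in \cite[\S6.4]{KMrel}, turns the relation into a chain homotopy on $\CI(Z(K))$. The formula for $\beta$ follows from \cite[\S2.3]{KMrel}.
\end{proof}

We use $\one$ also for the resulting generator of $\Inat(K_0)\cong\cR$. Put $\sigma=\tau^2-\tau^{-2}$. One checks that
\begin{equation}\label{eq:delta-restricted}
\delta=
\begin{cases}
\mp\frac12(\tau_2-\tau_2^{-1})(\tau_3-\tau_3^{-1})&\text{when }\tau=\pm1,\\[2pt]
\mp\frac i2(\tau_2+\tau_2^{-1})(\tau_3+\tau_3^{-1})&\text{when }\tau=\pm i.
\end{cases}
\end{equation}
So the ideal $(\sigma,\delta)$ is radical, and its zero set $N\subset\operatorname{Spec}\cR$ is a union of sixteen lines, each a copy of $\C^\times$. One of them is
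\[
   \ell=\{\tau_1=\tau_2=1\}.
\]
The ring $\cO$ is faithfully flat over the local ring at the generic point of $\ell$, and $(\sigma,\delta)\cO=\m$.

Let $G$ be the group of automorphisms of $\cR$ generated by the sign changes $\tau_j\mapsto-\tau_j$, the interchange of $\tau_2$ and $\tau_3$, and the simultaneous multiplication of all three $\tau_j$ by $i$. It permutes the sixteen lines transitively.

\begin{lemma}\label{lem:symmetry}
Let $K$ be a knot in $S^3$. The two eigenspaces of $\epsilon$ have isomorphic homology, and their minimal models have the same rank at every point. The function $x\mapsto r_x(K)$ and the isomorphism class of the module $\Inat(K)\oplus\Inat(K)$, with its relative mod $2$ grading, are invariant under $G$.
\end{lemma}

\begin{proof}
Multiplication by $i^r$ in degree $r$ mod $4$ commutes with $d$ up to a constant and anticommutes with $\epsilon$. This proves the first assertion. It remains to show that each generator of $G$ preserves $\CI(Z(K))$, up to equivalence and rescaling of $d$.

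The interchange of $\tau_2$ and $\tau_3$ is induced by a diffeomorphism. Along a loop in $\cB$ with instanton number $k$ and monopole numbers $l_j$, the map $h_j$ has degree $\pm2l_j$ and the spectral flow is $8k+4\sum l_j$ \cite{KMyaft}. Since the degrees are even, a sign change does not alter the local system. The same formulae show that $\CI(Z(K))$ has a $\Z/8$ grading in which each $\tau_j$ has degree $2$. Multiplication by $e^{2\pi ir/8}$ in degree $r$ then realizes the remaining generator.
\end{proof}

\subsection{Crossing changes, surgery and excision}\label{subsec:tools}

Recall the definition of $\KHI$ from \cite{KMsut,KMalex}. Write the $3$-torus as $\Theta_0\times S^1$, where $\Theta_0$ is a $2$-torus, and take $w=\{\mathrm{point}\}\times S^1$. Let $m_0$ be an essential simple closed curve in $\Theta_0\times\{\frac12\}$ that misses $w$. Given a knot $K$, form $Y_K$ by replacing a neighborhood of $m_0$ with the exterior of $K$, so that the meridian of $K$ is parallel to $m_0$. Then $\KHI(K)$ is the generalized eigenspace for $\beta=2$ in the instanton homology of $(Y_K,w)$.

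If $K$ has a Seifert surface, this surface joins a punctured torus dual to $m_0$ to form a closed surface $\bar F\subset Y_K$. The summand $\KHI(K,j)$ is the generalized eigenspace on which $\mu(\bar F)=2j$. For knots in $S^3$, the graded Euler characteristic is $\pm\Delta_K$ \cite{KMalex,Lim}, and the largest $j$ that occurs is the genus \cite{KMsut}.

We shall use four standard results.

\begin{enumerate}
\item[(T1)] \emph{Crossing changes} \cite{Kr}, \cite[Proposition~5.2]{KMyaft}. If $K$ and $K'$ differ by a crossing change, there are homogeneous maps between $\Inat(K)$ and $\Inat(K')$, in both directions, whose composites are $\sigma$ times a unit.

\item[(T2)] \emph{Floer's exact triangle} \cite{BD1,Sca}. Let $c$ be a framed circle in $Y\setminus K$. Let $Y_0$, $Y_1$ and $Y_\infty=Y$ be the surgeries on $c$, and add the core of the surgery torus to $w$ in any one of the three. Then the $2$-handle cobordisms give an exact sequence
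\[
 \cdots\to\Inat(Y_0,K)\to\Inat(Y_1,K)\to\Inat(Y_\infty,K)\to\Inat(Y_0,K)\to\cdots,
\]
in which the degrees of three consecutive maps have odd sum.

\item[(T3)] \emph{Excision along $S$} \cite{Str}, \cite[\S3]{Xie}. Cutting $Z(K)$ and $Z(K')$ along $S$ and regluing crosswise gives $Z(K\#K')$. The excision cobordism and its reverse induce maps
\[
  \Cnat(K)\otimes_\cR\Cnat(K')\ \underset{\bar\Phi}{\overset{\Phi}{\rightleftarrows}}\ \Cnat(K\#K'),
\]
which are inverse homotopy equivalences up to a non-zero constant. They commute, up to sign and homotopy, with the maps arising from cobordisms supported away from $S$. On homology, $\Phi(\one\otimes y)=y$.

\item[(T4)] \emph{Excision along tori} \cite{BD1}, \cite[\S7]{KMsut}, \cite[Theorem~5.6]{KMunknot}. Suppose $Z(K')$ contains a torus $\Theta$ that misses the singular set and $S$, meets $w$ once, and contains an essential curve $m$ which is a meridian of $L_1$ with its disk framing. Identify $\Theta$ with $\Theta_0\times\{0\}$ so that $m$ is parallel to $m_0$. Cutting $Z(K')$ and $Y_K$ along these tori and regluing crosswise gives $Z(K'\#K)$. After localizing at any point of $\ell$, the excision cobordism induces an equivalence
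\[
   \Cnat(K')\otimes_\C\KHI(K)\longrightarrow\Cnat(K'\#K).
\]
\end{enumerate}

In (T4), the excision theorem is a statement about the generalized eigenspaces for $\beta=2$. By Lemma~\ref{lem:relations}, $\beta=2$ along $\ell$, so these eigenspaces account for the whole of the localized complexes $\Cnat$.

The references state (T2)--(T4) with constant coefficients. Their proofs apply to $\Gamma_3$ for the following reasons. The factors that $\Gamma_3$ attaches to instantons are multiplicative under gluing. In (T2), the cobordisms are products near the singular set, and each piece that splits off from their interior in a family of metrics is disjoint from that set, so its factor is $1$. In (T3) and (T4), the composite of the excision cobordism and its reverse, in either order, becomes a product if we cut it along $S^1\times S$ or $S^1\times\Theta$ and attach two copies of $D^2\times S$ or $D^2\times\Theta$. The proof requires only that the relevant eigenspace for this $3$-dimensional cross-section be free of rank one, generated by the invariant of the cap. For $S^1\times\Theta$ there is no singular set, and for $S^1\times S$ we recalled this fact above.

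\section{The connection}\label{sec:connection}

\subsection{The operator defined by a Seifert surface}

Let $K$ be a knot with a Seifert surface. Join $p_1$ to $p_2$ by an arc $\gamma$ in $S$, and let $F\subset Z(K)$ be the boundary sum of the Seifert surface with the annulus $S^1\times\gamma$. Its oriented boundary is $\pm(L_1-L_2)$, and we use $F$ to frame these two strands. The pull-back of $\mathbb E$ to $\cB\times F$ is an ordinary $\mathit{SO}(3)$ bundle, reducing to $\R\oplus\mathbb V_j$ over $\cB\times L_j$. Let $\hat F$ be the closed surface obtained by attaching disks $D_1$ and $D_2$ to $F$. The point of the construction is that the bundle has a natural extension over $\tilde\cB\times\hat F$.

To describe the extension, let $s\in\R/\Z$ be a coordinate on $L_j$, starting at $p_j$. Choose a connection $\mathbb A_j$ on $\mathbb V_j$ over $\cB\times\{p_j\}$. Normalize connection forms so that curvature is the Euler form, and write the curvature of $\mathbb A_j$ as $2\omega_j$. Parallel transport along $L_j$, corrected by the rotation through $2\pi s\tilde h_j$, identifies $\mathbb V_j$ over $\tilde\cB\times L_j$ with the pull-back of its restriction to $p_j$. Under this identification, the connection $\mathbb A_j\pm\tilde h_j\,ds$ is invariant under deck transformations, for a sign that depends only on conventions. It therefore descends to $\cB\times L_j$, and we extend it to an $\mathit{SO}(3)$ connection over $\cB\times F$.

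Over $\tilde\cB\times D_j$ we take the pull-back bundle, with the connection $\mathbb A_j\pm\tilde h_j\rho\,ds$. Here $\rho$ is a radial function equal to $0$ near the center of the disk and to $1$ near its boundary. The Pontryagin form there is
\[
   \bigl(2\omega_j\pm d(\tilde h_j\rho\,ds)\bigr)^2,
\]
whose integral over $D_j$ is $\pm4\tilde h_j\omega_j$. The two disks enter $\hat F$ with opposite orientations. So, for one of the two orientations of $F$, which we now fix, the integral of $-\frac14p_1$ over $\hat F$ is a closed $2$-form on $\tilde\cB$ of the shape
\begin{equation}\label{eq:form}
   \mu_F=\mu_0+\tilde h_1\omega_1-\tilde h_2\omega_2 ,
\end{equation}
where $\mu_0$ is pulled back from $\cB$.

A $2$-cocycle on $\tilde\cB$ acts on the Floer complex by evaluation on the compactified $2$-dimensional spaces of trajectories. (See \cite[\S7.3]{Don}, or \cite[\S25]{KMbook} for the formalism with cochains.) The verification that this is a chain map involves moduli spaces of dimension at most $3$. Bubbling lowers the dimension by at least $4$, so it plays no role. We make all auxiliary choices on $\cB$ and lift them to $\tilde\cB$, so that the construction is linear in the cocycle and natural for deck transformations. The cocycle given by $\omega_j$ then represents $\hat\delta_j$.

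\begin{definition}
We write $\nabla:\CI(Z(K))\to\CI(Z(K))$ for the $\C$-linear chain map defined by $\mu_F$. It has even degree.
\end{definition}

The deck transformations $\tau_1$, $\tau_2$ and $\tau_3$ change \eqref{eq:form} by $\omega_1$, $-\omega_2$ and $0$ respectively. Thus $[\nabla,\tau_1]=\tau_1\hat\delta_1$, $[\nabla,\tau_2]=-\tau_2\hat\delta_2$ and $[\nabla,\tau_3]=0$. For general $f\in\cR$, it follows that
\begin{equation}\label{eq:commutator}
   [\nabla,f]=\theta_1(f)\,\hat\delta_1-\theta_2(f)\,\hat\delta_2
\end{equation}
at the chain level.

\subsection{Cobordisms}

Let $W$ be a connected orbifold cobordism from $Z^1\sqcup\dots\sqcup Z^r$ to $Z^0$, with any choice of $w_2$. Suppose that each end $Z^a$ is either of the form $Z(K)$, with a surface $F^a$ as above, or is an admissible $3$-manifold without singular set, containing a closed surface $F^a$. In the second case we write $\nabla$ for $\mu(F^a)$. We say that $W$ is \emph{compatible} with these surfaces if:
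\begin{enumerate}
\item[(i)] its singular set consists of three connected planar surfaces $\Sigma_j$, bounded by the copies of $L_j$, and the framings extend over the $\Sigma_j$;
\item[(ii)] after pushing off along these framings, the cycle $F^0-\sum_{a\ge1}F^a\pm(\Sigma_1-\Sigma_2)$ bounds in the complement of the singular set.
\end{enumerate}

\begin{proposition}\label{prop:Leibniz}
If $W$ is compatible, then the multilinear map it induces on homology satisfies
\[
  \nabla\,I(W)(y_1,\dots,y_r)=\sum_{a=1}^{r}I(W)(y_1,\dots,\nabla y_a,\dots,y_r).
\]
\end{proposition}

\begin{proof}
Form a space $\hat W$ by attaching a disk to each boundary circle of each $\Sigma_j$, so that $\Sigma_j$ becomes a sphere $\hat\Sigma_j$. Given a connection on $W$ and lifts $\tilde h_j$ at all the ends, the construction above extends $\mathbb V_j$ over $\hat\Sigma_j$. Let $\tilde\cB(W)$ be the space of such data for which all three extensions have degree zero. This condition says that the outgoing lift is the sum of the incoming lifts and the curvature integral over $\Sigma_j$. That is the rule defining $I(W)$ with local coefficients. So $I(W)$ is the map obtained by counting instantons in $\tilde\cB(W)$.

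The two sides of the formula are both obtained by evaluating a $2$-dimensional class on the moduli spaces in $\tilde\cB(W)$. The classes are the slant products of $-\frac14p_1(\mathbb E)$ with $\hat F^0$ and with $\sum_{a\ge1}\hat F^a$. By (ii), these two cycles in $\hat W$ differ in homology by $\pm(\hat\Sigma_1-\hat\Sigma_2)$. Over $\tilde\cB(W)\times\hat\Sigma_j$ we have $p_1(\mathbb E)=e(\mathbb V_j)^2$. Since $\hat\Sigma_j$ is a sphere on which $\mathbb V_j$ has degree zero, $e(\mathbb V_j)$ is pulled back from $\tilde\cB(W)$. The slant product of its square with $\hat\Sigma_j$ is therefore zero, and the two classes are equal.
\end{proof}

The proposition applies to a cylinder, so $\nabla$ commutes with $\epsilon$ on homology. For a knot in $S^3$ it also shows that the action of $\nabla$ on homology is independent of the choices made. It applies to the cobordisms in (T2) whenever $c$ is disjoint from $F$. It applies to both cobordisms in (T3), provided that we regard one outgoing end of the reverse cobordism as an incoming end with the opposite orientation.

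Combining \eqref{eq:commutator} with Lemma~\ref{lem:relations}, we find that on $\Inat(K)$
\begin{equation}\label{eq:connection}
   \nabla(fy)=\xi(f)\,y+f\,\nabla y,\qquad\text{where}\quad \xi=\delta_1\theta_1-\delta_2\theta_2 .
\end{equation}
For the unknot, $\nabla\one=f\one$ for some $f$. Applying the proposition to $\Phi(\one\otimes\one)=\one$ gives $f=2f$, so
\begin{equation}\label{eq:unit}
   \nabla\one=0 .
\end{equation}

\subsection{The vector field}

Write $P=a+b+c+d$, with the four terms in the order given in the introduction. Then $\delta_1=-\frac12(a+b-c-d)$ and $\delta_2=-\frac12(a-b+c-d)$, so
\[
 \xi(\delta)=\tfrac14\bigl((a+b)^2-(c+d)^2-(a-b)^2+(c-d)^2\bigr)=ab-cd .
\]
Thus
\begin{equation}\label{eq:xi}
   \xi(\tau)=\delta\tau,\qquad \xi(\delta)=\sigma,\qquad \xi(\tau_3)=0 .
\end{equation}
From \eqref{eq:UV} we now obtain
\begin{equation}\label{eq:xiUV}
   \xi(U)=-(\tau+\tau^{-1})\,U,\qquad \xi(V)=(\tau+\tau^{-1})\,V .
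\end{equation}
We also have $\xi(\sigma)=2\delta(\tau^2+\tau^{-2})$, and $\tau^2+\tau^{-2}$ is a unit modulo $\sigma$. So \emph{an ideal that is stable under $\xi$ and contains $\sigma$ also contains $\delta$.}

\begin{proposition}\label{prop:support}
For a knot $K$ in $S^3$, the module $\Inat(K)$ is locally free of rank one outside $N$, and lies there in a single parity.
\end{proposition}

\begin{proof}
By (T1), the assertion holds where $\sigma\ne0$. The set where it fails is cut out by the product of the first Fitting ideal of one parity and the zeroth Fitting ideal of the other. The Fitting ideals of a module with a connection \eqref{eq:connection} are stable under $\xi$. Indeed, lifting the connection to a presentation with matrix $M$ gives $\xi(M)=MQ-Q'M$ for some matrices $Q$ and $Q'$, so $\xi$ preserves each ideal of minors. In characteristic zero, the radical of a $\xi$-stable ideal is $\xi$-stable. The radical in question contains $\sigma$, and hence also $\delta$.
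\end{proof}

For knots in $S^3$, we declare the parity in this proposition to be even.

\subsection{The grading}\label{subsec:grading}

The derivations $\theta_1$ and $\theta_2$ extend $\Bbbk$-linearly to $\cO$. By \eqref{eq:commutator}, $\nabla$ extends to $\CI(Z(K))\otimes\cO$. By \eqref{eq:xiUV}, the derivation $E=(\tau+\tau^{-1})^{-1}\xi$ of $\cO$ is
\[
    E=V\frac{\partial}{\partial V}-U\frac{\partial}{\partial U}.
\]
An \emph{$E$-connection} on an $\cO$-module is a $\Bbbk$-linear map $A$ with $A(fy)=E(f)y+fAy$.

Let $C(K)$ be the minimal model of $\Cnat(K)\otimes\cO$, and let $H(K)=\Inat(K)\otimes\cO$ be its homology. When $K$ has a Seifert surface, $H(K)$ carries the $E$-connection
\[
   A=(\tau+\tau^{-1})^{-1}\nabla .
\]
Proposition~\ref{prop:Leibniz} continues to hold over $\cO$, and with $A$ in place of $\nabla$.

\begin{lemma}\label{lem:lift}
The operator $A$ on $H(K)$ is induced by an even chain map of $C(K)$ that is an $E$-connection.
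\end{lemma}

\begin{proof}
Let $\iota$ and $\pi$ be the inclusion and projection for the summand $C(K)$ of $\CI(Z(K))\otimes\cO$. By Lemma~\ref{lem:relations} there are odd $\cO$-linear maps $\eta_j$ with
\[
   \pi\hat\delta_j\iota-\delta_j=d\eta_j+\eta_jd .
\]
Choose a basis of $C(K)$, let $\theta_j$ act on coefficients, and put $\eta=\eta_1\theta_1-\eta_2\theta_2$. The chain map
\[
   \nabla'=\pi\nabla\iota-(d\eta+\eta d)
\]
induces $\nabla$ on homology. From \eqref{eq:commutator} we get $[\nabla',f]=\theta_1(f)\delta_1-\theta_2(f)\delta_2=\xi(f)$. It remains to divide by the unit $\tau+\tau^{-1}$.
\end{proof}

We fix such a lift and call it $A$ also.

An $E$-connection on a finitely generated $\cO$-module $M$ preserves each $\m^rM$. Decomposing the finite-dimensional spaces $M/\m^rM$ into generalized eigenspaces and passing to the limit, we obtain a decomposition $M=\prod_{\lambda\in\Bbbk}M_\lambda$. We say that the elements of $M_\lambda$ are homogeneous of \emph{weight} $\lambda$. Multiplication by $U$ or $V$ changes the weight by $-1$ or $+1$, and a homomorphism that commutes with the connections preserves weights. By Nakayama's lemma, $M$ has a minimal generating set of homogeneous elements. In $\cO$ itself, with the connection $E$, a non-zero homogeneous element is a monomial $U^aV^b$ times a unit of $\Bbbk[[UV]]$.

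\begin{definition}
For $K\subset S^3$, we write $\CKI(K)$ for the complex $C(K)$ with the weights defined by $A$.
\end{definition}

\begin{proof}[Proof of Theorem~\ref{thm:structure}, parts (a), (c) and (d)]
Choose a homogeneous basis. Part (a) holds because $C(K)$ is minimal and $A$ commutes with $d$. Part (c) follows from Proposition~\ref{prop:support}.

For (d), two sets of choices, including the choices in Lemma~\ref{lem:lift}, give minimal complexes related by an equivalence $f$ that preserves weights on homology. Using homogeneous bases, write $f=\sum f_\lambda$, where $f_\lambda$ shifts weights by $\lambda$. Each $f_\lambda$ is a chain map, and those with $\lambda\ne0$ induce zero on homology. So $f_0$ is a quasi-isomorphism, and hence an isomorphism.
\end{proof}

That the weights are integers will follow from part (b).

\begin{lemma}\label{lem:monomial}
For $K\subset S^3$, the quotient of $H(K)$ by its torsion is isomorphic to a monomial ideal of finite colength in $\cO$, by an isomorphism that preserves weights up to an overall shift.
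\end{lemma}

\begin{proof}
The quotient embeds in the double dual $H(K)^{**}$, which is free of rank one and inherits an $E$-connection. The embedding has finite colength by Proposition~\ref{prop:support}. Identify $H(K)^{**}$ with $\cO$ by a homogeneous generator. The image is then an ideal generated by homogeneous elements, and these are monomials up to units.
\end{proof}

\section{The trefoil and a knot in $S^1\times S^2$}\label{sec:trefoil}

\subsection{An exact triangle}

Let $K_0\cup c$ be the Whitehead link, drawn so that $c$ is a round circle whose disk meets $K_0$ twice. Choose the handedness so that $+1$ surgery on $c$ turns $K_0$ into a trefoil $T$. Let $B$ be the image of $K_0$ in the $0$-surgery $S^1\times S^2$, with $w$ the core of the surgery torus. There is a Seifert surface for $K_0$ disjoint from $c$, and we use it for all three knots. We have an exact sequence
\begin{equation}\label{eq:triangle}
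  \cdots\to\Inat(B)\to\Inat(T)\xrightarrow{\ \phi\ }\Inat(K_0)\to\Inat(B)\to\cdots,
\end{equation}
whose maps commute with $\nabla$. There is a similar sequence after forming the connected sum with any knot in $S^3$.

\begin{proposition}\label{prop:trefoil}
The map $\phi$ is injective, and its image is the ideal $(\sigma,\delta)\subset\cR$. Consequently $\Inat(B)\cong\cR/(\sigma,\delta)$, generated by the image of $\one$.
\end{proposition}

\begin{proof}
One crossing change moves $B$ into a ball. There is then a $2$-sphere which misses the singular set and meets $w$ once, so there are no flat connections. By (T1), $\sigma$ annihilates $\Inat(B)$. The annihilator is stable under $\xi$ by \eqref{eq:connection}, so it contains $\delta$ also. Thus $(\sigma,\delta)$ annihilates the kernel and cokernel of $\phi$.

The trefoil group has two conjugacy classes of traceless representations, one abelian and one irreducible. Both are non-degenerate. Gluing them to the two flat connections on $Z_3$, we see that the critical set for $Z(T)$ consists of two points and two circles. It is Morse--Bott, by the Mayer--Vietoris sequence. After a perturbation there are six generators, so Lemma~\ref{lem:symmetry} gives $r_x(T)\le3$ for all $x$. The Euler characteristic is $1$, so $r_x(T)$ is $1$ or $3$.

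At $x=(1,1,1)$ the coefficients are constant, and we can apply the connected sum theorem of Daemi and Scaduto for a knot and an admissible link \cite[\S8]{DS1}. It expresses $\CI(Z(T))$ in terms of their complex $\widetilde C(T)$, the complex $\CI(Z_3)$, and the operator on the latter defined by the Euler class of the base-point fibration. This operator is a multiple of $\hat\delta_1$, which is zero at $x$. The theorem therefore gives the tensor product $\widetilde C(T)\otimes\CI(Z_3)$. The homology of $\widetilde C(T)$ is the reduced singular instanton homology with constant coefficients \cite[Theorem~8.9]{DS1}, which has dimension $3$ for a trefoil \cite{KMunknot}. Hence $r_x(T)=3$ at this point.

At a point with $r_x(T)=3$, the minimal model has rank $2$ in even degree and rank $1$ in odd degree. The two components of $d$ are a column and a row whose product, a $2\times2$ matrix, is zero. So one of them vanishes. Let $f_1$ and $f_2$ be the entries of the other. Near $x$, the set where the rank is $3$ is cut out by $f_1$ and $f_2$, and it lies in $N$ by Proposition~\ref{prop:support}. This set is therefore a non-empty union of lines of $N$. It is invariant under $G$, so it is all of $N$.

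Now localize at any closed point $x\in N$. The elements $f_1,f_2$ form a regular sequence, and $(f_1,f_2)$ has radical $(\sigma,\delta)$. Suppose that the non-zero component of $d$ went from even degree to odd. The even homology would then be free, generated by the vector $(f_2,-f_1)$. Any chain map to $\cR_x$ sends this vector to a non-unit, so the cokernel of $\phi$ would have support in codimension at most one. This is impossible.

So $d$ goes from odd degree to even, and $\Inat(T)_x$ is isomorphic to the ideal $(f_1,f_2)$. The map $\phi$ is multiplication by an element of $\cR_x$ which is invertible outside $N$, and hence is a unit. Therefore $\Inat(B)_x\cong\cR_x/(f_1,f_2)$, and
\[
  (\sigma,\delta)\subset(f_1,f_2)\subset\sqrt{(\sigma,\delta)}=(\sigma,\delta).
\]
This proves the proposition at the points of $N$. Elsewhere, $\phi$ is an isomorphism.
\end{proof}

\subsection{The rank of the complex}

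The disk bounded by $c$ closes up to a sphere in $S^1\times S^2$. This sphere meets $B$ twice, with opposite signs, and meets $w$ once. Tubing it along an arc of $B$ produces a torus $\Theta\subset Z(B)$ that satisfies the hypotheses of (T4). The same tubing construction is used in \cite{KMalex}.

\begin{proposition}\label{prop:rank}
For any knot $K$, in any $3$-manifold, and any point $x$ of $\ell$, we have $r_x(K)=\dim\KHI(K)$. Further, $C(K)/\m C(K)$ is isomorphic to $\KHI(K)\otimes\Bbbk$ as a space with a relative mod $2$ grading.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:trefoil} and ($*$), the complex $\Cnat(B)$ is equivalent to the Koszul complex on $\sigma$ and $\delta$. So $r_x(B)=4$. The two excision theorems give equivalences at $x$,
\[
   \Cnat(B)\otimes_\cR\Cnat(K)\simeq\Cnat(B\#K)\simeq\Cnat(B)\otimes_\C\KHI(K).
\]
Tensoring with $\kappa(x)$ gives $4r_x(K)=4\dim\KHI(K)$. Over $\cO$, the Koszul complex is a resolution of $\Bbbk$, and taking homology gives the second assertion.
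\end{proof}

\section{Comparing the two gradings}\label{sec:compare}

Let $K$ be a knot in $S^3$. We work over $\cO$ throughout this section. Given an even operator on a finite-dimensional $\Z/2$-graded vector space, its \emph{spectrum} will mean its eigenvalues, with multiplicity, recorded separately in the two parities. Our aim is to show that $A$ on $C(K)/\m C(K)$ has the same spectrum as $\frac12\mu(\bar F)$ on $\KHI(K)$. We compare both with $H(B\#K)$.

\subsection{Excision along the torus}

\begin{lemma}\label{lem:torus}
The spectrum of $A$ on $H(B\#K)$ is that of $\frac12\mu(\bar F)$ on $\KHI(K)$, up to an overall change of parity.
\end{lemma}

\begin{proof}
The surface $F\subset Z(B)$ has intersection number $\pm1$ with $m$. It therefore meets $\Theta$ in a cycle whose class forms a basis of $H_1(\Theta)$ together with $m$. In (T4), choose the identification of the tori so that this class corresponds to $\bar F\cap\Theta_0$. The surfaces $F$ and $\bar F$ can then be cut and reglued along with the $3$-manifolds. The result is homologous to the surface that we use for $B\#K$, and the excision cobordism is compatible with the three surfaces.

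By Proposition~\ref{prop:Leibniz}, the isomorphism
\[
   H(B)\otimes_\C\KHI(K)\longrightarrow H(B\#K)
\]
takes $\nabla\otimes1+1\otimes\mu(\bar F)$ to $\nabla$. The space $H(B)\cong\cO/\m$ is spanned by the image of $\one$, so $\nabla$ is zero on it by \eqref{eq:unit}. Finally, $\tau+\tau^{-1}$ acts as $2$.
\end{proof}

\subsection{Excision along the sphere}

Proposition~\ref{prop:Leibniz} controls $A$ only on products of homology classes, and these do not in general span the homology of a connected sum. For connected sums with the trefoil, we can control the remaining classes by using the reverse cobordism.

By Proposition~\ref{prop:trefoil} and ($*$), the complex $C(T)$ is the minimal resolution of $\m$. It has a basis $e_1,e_2$ in even degree and $e$ in odd degree, with
\[
   de=Ve_1-Ue_2,\qquad \phi(e_1)=U,\qquad \phi(e_2)=V .
\]
Let $X=C(T)\otimes_\cO C(K)$. Its homology $H(X)$ has two $E$-connections. The first, $A'$, is induced by the chain map $A\otimes1+1\otimes A$. The second, $A''$, is obtained from the operator $A$ on $H(T\#K)$ by means of $\Phi$. Their difference is $\cO$-linear.

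Let $e^*$ be the functional dual to $e$, and let $\partial:H(X)\to H(K)$ be the map induced by $e^*\otimes1$. There is an exact sequence
\[
   H(K)^{\oplus2}\longrightarrow H(X)\xrightarrow{\ \partial\ }H(K)\xrightarrow{(V,-U)}H(K)^{\oplus2}.
\]
So $M=\ker\partial$ is spanned by products of classes in $H(T)$ and $H(K)$, and the image of $\partial$ is annihilated by $\m$.

\begin{lemma}\label{lem:two}
The connections $A'$ and $A''$ preserve $M$, and they agree both on $M$ and on $H(X)/M$.
\end{lemma}

\begin{proof}
On a product of homology classes, both are given by the Leibniz rule: $A'$ by its definition, and $A''$ by Proposition~\ref{prop:Leibniz}. This deals with $M$.

We have $Ae=fe$ for some $f\in\cO$. Since $\m$ annihilates the image of $\partial$, it follows that
\[
   \partial A'=(A+\lambda')\,\partial ,
\]
where $\lambda'$ is the constant term of $f$.

Next, the class $[e^*]$ spans the odd part of $H(\bar T)$, which is one-dimensional. So $A[e^*]=-\lambda''[e^*]$ for some $\lambda''\in\Bbbk$. Regard the reverse excision cobordism as having incoming ends $Z(T\#K)$ and $Z(\bar T)$, and outgoing end $Z(K)$. Up to sign, the map $\partial\bar\Phi$ is obtained from it by inserting $[e^*]$ at the second incoming end. Since $\bar\Phi$ is a constant multiple of $\Phi^{-1}$, Proposition~\ref{prop:Leibniz} gives
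\[
   \partial A''=(A+\lambda'')\,\partial .
\]
Thus $\partial(A''-A')=\lambda\partial$, where $\lambda=\lambda''-\lambda'$ is independent of $K$.

To find $\lambda$, take $K=\bar T$. Then $X$ is the endomorphism complex of $C(T)$, and its even homology is $\operatorname{End}_\cO(\m)=\cO$. The generator is sent by $\partial$ to $\pm[e^*]\ne0$. The linear map $A''-A'$ vanishes on $\m$ times the generator, since that lies in $M$. As the even homology is torsion-free, the map vanishes on the generator too. So $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}, part (b)]
Consider the map
\[
   \psi=\phi\otimes1:H(X)\longrightarrow H(K).
\]
Under $\Phi$, it becomes (up to sign) the map $H(T\#K)\to H(K)$ in the surgery exact sequence. So it intertwines $A''$ with $A$. It also intertwines $A'$ with $A$. Indeed, $\phi$ commutes with $A$ on homology, and therefore on $C(T)$, whose even elements are all cycles; and on $C(K_0)=\cO$ we have $A=E$, by \eqref{eq:unit}.

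The map $\phi\otimes1$ identifies $X$ with $\m C(K)$ up to quasi-isomorphism. The inclusion $\m C(K)\subset C(K)$ therefore gives an exact sequence
\[
   0\to\operatorname{coker}\psi\to C(K)/\m C(K)\to\ker\psi\to0,
\]
in which the operator on $\ker\psi$ is $A'$. The surgery triangle gives an exact sequence
\[
   0\to\operatorname{coker}\psi\to H(B\#K)\to\ker\psi\to0,
\]
in which the operator on $\ker\psi$ is $A''$. In both sequences the operator on the cokernel is induced by $A$, and the two maps have opposite parities.

By Lemma~\ref{lem:two}, the operators $A'$ and $A''$ agree on $M\cap\ker\psi$ and on the quotient of $\ker\psi$ by this subspace. So they have the same spectrum on $\ker\psi$. It follows that $A$ has the same spectrum on $C(K)/\m C(K)$ as on $H(B\#K)$, up to an overall change of parity. Lemma~\ref{lem:torus} now identifies the weights with the Alexander gradings of $\KHI(K)$. The parities agree because both Euler characteristics are $1$.
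\end{proof}

\section{L-space knots}\label{sec:Lspace}

\subsection{A resolution from surgery}

Let $K$ be a non-trivial positive instanton L-space knot of genus $g$. (For the unknot there is nothing to prove.) Fix an integer $n\ge2g$. Write $K_r^\circ$ for the unknot in $S^3_r(K)$, and $K^*$ for the core of the surgery torus in $S^3_{n+1}(K)$. We need three facts.
\begin{enumerate}
\item[(1)] The manifold $S^3_r(K)$ is an instanton L-space for every rational $r\ge2g-1$ \cite[Theorem~1.15]{BS}.
\item[(2)] For a positive integer $r$, the group $\KHI(K^\circ_r)\cong I^\sharp(S^3_r(K))$ has Euler characteristic $\pm r$ \cite{Sca}.
\item[(3)] If a knot has exterior with $H_1\cong\Z$, and all surgeries on it with $|r|$ sufficiently large are instanton L-spaces, then the dimension of its $\KHI$ is the order of $H_1$ of the ambient manifold \cite[Theorem~1.17]{LY}.
\end{enumerate}
Large surgeries on $K^*$ are surgeries on $K$ with slope close to $n+1$. So (1) and (3) give $\dim\KHI(K^*)=n+1$.

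\begin{proposition}\label{prop:resolution}
There is an exact sequence $0\to\cO^n\to\cO^{n+1}\to H(K)\to0$, and $H(K)$ lies in even degree.
\end{proposition}

\begin{proof}
Let $\lambda_n$ be a curve of slope $n$ on the boundary of a neighborhood of $K$, pushed into the exterior. We take $\lambda_n$ as the singular knot, and apply (T2) to the surgeries on $K$ with slopes $n$, $n+1$ and $\infty$. We add the core to $w$ in the last of these. It bounds there, so the homology group is unaffected.

In the first manifold $\lambda_n$ bounds a disk. In the second it is isotopic to $K^*$, and in the third it is isotopic to $K$. So we have an exact sequence
\begin{equation}\label{eq:first}
  \cdots\to H(K_n^\circ)\to H(K^*)\to H(K)\to\cdots .
\end{equation}
The curve $\lambda_{n+2}$ and the slopes $n+1$, $n+2$, $\infty$ similarly give
\[
  \cdots\to H(K^*)\to H(K^\circ_{n+2})\to H(K)\to\cdots .
\]

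By (2) and Proposition~\ref{prop:rank}, the complex $C(K_r^\circ)$ has Euler characteristic $\pm r$. The first sequence shows that the Euler characteristic of $C(K^*)$ has absolute value $n\pm1$, and the second shows that this value is $n+2\pm1$. So it is $n+1$. On the other hand, Proposition~\ref{prop:rank} says that $C(K^\circ_n)$ and $C(K^*)$ have ranks $n$ and $n+1$. Each of these two complexes therefore lies in a single parity and has zero differential.

The first map in \eqref{eq:first} is thus a map $\cO^n\to\cO^{n+1}$. If its kernel has rank $\rho$, then $H(K)$ has rank $1+2\rho$. So the map is injective, and $H(K)$ is its cokernel. This lies in a single parity, which is even by our convention.
\end{proof}

\subsection{The staircase}

The torsion submodule of $H(K)$ has finite length, by Proposition~\ref{prop:support}. By Proposition~\ref{prop:resolution} and the Auslander--Buchsbaum formula, $H(K)$ has depth at least one. So it is torsion-free. Lemma~\ref{lem:monomial} identifies it with a monomial ideal $J$ of finite colength, with weights shifted by some constant $w_0$. Write the minimal generators of $J$ as $U^{a_i}V^{b_i}$, with
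\[
  0=a_0<a_1<\dots<a_k,\qquad b_0>b_1>\dots>b_k=0 .
\]
By ($*$), the complex $C(K)$ is the minimal resolution of $J$. The syzygies of $J$ are generated by one relation for each pair of consecutive generators, at the monomial $U^{a_i}V^{b_{i-1}}$. Theorem~\ref{thm:structure}(b) now gives
\[
  \Delta_K(t)=t^{w_0}\Bigl(\sum_{i=0}^{k}t^{\,b_i-a_i}-\sum_{i=1}^{k}t^{\,b_{i-1}-a_i}\Bigr).
\]
The derivative of the right-hand side at $t=1$ is $w_0$, so the symmetry of $\Delta_K$ forces $w_0=0$. There is no cancellation in the formula, because
\[
   b_0-a_0>b_0-a_1>b_1-a_1>\dots>b_k-a_k .
\]
So $n_{2i}=b_i-a_i$ and $n_{2i-1}=b_{i-1}-a_i$. Solving these equations gives $J=J_K(U,V)$, and the minimal resolution is the complex displayed in Theorem~\ref{thm:Lspace}. The symmetry of $\Delta_K$ also shows that $J_K$ is unchanged when $U$ and $V$ are interchanged.

\subsection{The module over $\cR$}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:Lspace}]
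Let $x$ be a closed point of $\ell$. By Proposition~\ref{prop:rank}, the minimal model of $\Cnat(K)$ at $x$ has the same rank as $C(K)$. It therefore remains minimal when we extend scalars to $\cO$, and becomes isomorphic to $C(K)$. So its differential is zero on the even part and injective on the odd part. Thus $\Inat(K)_x$ lies in even degree and has projective dimension at most one. By Lemma~\ref{lem:symmetry} the same holds at every point of $N$, and by Proposition~\ref{prop:support} it holds everywhere.

The associated primes of $\Inat(K)$ consequently have height at most one. As the module is locally free outside $N$, it is torsion-free. Its double dual is free, because $\cR$ is a unique factorization domain. Hence $\Inat(K)$ is isomorphic to an ideal $\mathfrak a$ for which $\cR/\mathfrak a$ is supported on $N$. This quotient has projective dimension at most two, so $\mathfrak a$ has no embedded primes. The ideal $\mathfrak a$ can be recovered as the annihilator of the cokernel of the map from $\Inat(K)^{\oplus2}$ to its double dual. It is therefore invariant under $G$.

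The ideal $\mathfrak b=J_K(U,V)\cdot J_K(U',V')$ has the same properties. Indeed, the ideals $(U,V)$ and $(U',V')$ of $\cR$ are comaximal, and their zero sets have union $N$. Each pair is a regular sequence, so the resolution of $J_K$ remains exact over $\cR$, and $\mathfrak b$ has no embedded primes. Each generator of $G$ permutes $U,V,U',V'$ up to scalars, either preserving or interchanging the two pairs. So $\mathfrak b$ is invariant under $G$.

We have shown that $\mathfrak a\cO=J_K(U,V)\cO=\mathfrak b\cO$. By faithful flatness, the two ideals agree at the generic point of $\ell$. By symmetry they agree at the generic points of all sixteen lines, and so $\mathfrak a=\mathfrak b$. The statement about $\Cnat(K)$ follows from ($*$).
\end{proof}

\subsection{Algebraic knots}\label{subsec:examples}

Surgery with slope $pq+1$ on the $(p,q)$ cable of a knot $K$ is the same as surgery with slope $(pq+1)/p^2$ on $K$ \cite{Gor}. By fact (1) above, the cable of a non-trivial positive instanton L-space knot of genus $g$ is again such a knot if $q/p\ge2g-1$. An algebraic knot is obtained from a positive torus knot by a sequence of cablings that satisfy this inequality \cite{Hed}. So Theorem~\ref{thm:Lspace} applies to every algebraic knot.

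\section{Further remarks}\label{sec:further}

\subsection{Genus and double points}

For $K\subset S^3$, let $\mathfrak z(K)\subset\cO$ be the ideal of finite colength in Lemma~\ref{lem:monomial}. It is the counterpart, in our setting, of the concordance ideals of \cite{KMconc,DS2,DISST}. As in those papers, if $K$ bounds an immersed surface in the $4$-ball with genus $\gamma$ and with $\nu$ positive double points, then
\[
   \delta^\gamma\sigma^\nu\in\mathfrak z(K).
\]

Here is the argument. Up to units, a positive twist or a finger move multiplies the map induced by a surface by $\sigma$, a negative twist leaves it unchanged, and a standard handle multiplies it by $\delta$ \cite{Kr,KMyaft}. Any two connected surfaces are related by these moves and their inverses. So the image of $\one$, divided by $\delta^\gamma\sigma^\nu$, is independent of the surface up to a unit. Computing it from an embedded surface and from an immersed disk shows that it has no poles, and so lies in $H(K)^{**}$. The same applies to surfaces from $K$ to the unknot, and the composite of the two normalized maps is a unit. The normalized image of $\one$ therefore generates $H(K)^{**}$, and the claim follows.

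One reason for introducing such ideals in \cite{KMconc} was that they might control $\gamma$ and $\nu$ independently. For the present ideal, the grading limits what can be expected.

\begin{corollary}
For every knot $K\subset S^3$ and every $r\ge0$, the conditions $\delta^r\in\mathfrak z(K)$, $\sigma^r\in\mathfrak z(K)$ and $\m^r\subset\mathfrak z(K)$ are equivalent. Thus $\mathfrak z(K)$ gives the same lower bound for the slice genus as for the number of positive double points of an immersed disk.
\end{corollary}

\begin{proof}
Up to units, $\delta=V+U$ and $\sigma=V-U$. In characteristic zero, every monomial of degree $r$ occurs in $(V\pm U)^r$, and $\mathfrak z(K)$ is a monomial ideal.
\end{proof}

This says nothing about the invariants in characteristic $2$, or about those derived from the Chern--Simons filtration. The latter do separate the two quantities \cite{DS2}.

\subsection{Elliptic curves}

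By \eqref{eq:xi}, the field $\xi$ is tangent to the curves
\[
   \delta^2=\tau^2+\tau^{-2}-\beta
\]
in the $(\tau,\delta)$ plane. For $\beta\ne\pm2$ these curves have genus one, and $\xi$ is a translation-invariant vector field on them. The four zeros of $\xi$ are the nodes of the two singular curves, and
\[
   UV=2-\beta,\qquad U'V'=-2-\beta .
\]
So $U$ and $V$ define the two branches at a node. The appearance of elliptic curves parametrized by the point class recalls the blow-up formula of Fintushel and Stern \cite{FS}.

\subsection{Comparison with other invariants}

Setting $\tau=1$ makes $U$ and $V$ both equal to $\delta$, and takes $J_K(U,V)$ to the ideal generated by $\delta^{\min(a_i+b_i)}$. For a torus knot, the exponent is $-\Upsilon_K(1)$. This is consistent with the calculation in \cite{DS2} that the singular Fr{\o}yshov invariant of a torus knot drops by exactly this amount when the local system is made trivial.

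It is natural to conjecture that $\CKI(K)$ is isomorphic to the completed knot Floer complex over $\Bbbk[[U,V]]$ for every knot. We have not proved this in general. In particular, we have not constructed a counterpart of the integer Maslov grading, nor compared the reductions of our differential modulo $U$ and $V$ with the differentials of \cite{LY}.

\end{document}
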